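\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{constr}[subsubsection]{Construction}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{strategy}[subsubsection]{Strategy}
\numberwithin{equation}{section}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\DMod}{DMod}
\DeclareMathOperator{\Whit}{Whit}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Gen}{Gen}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ext}{\mathrm{ext}}
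\newcommand{\Ga}{\mathbb G_a}
\newcommand{\OO}{\mathbb O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\pfof}[1]{\noindent\emph{Proof of #1.} }
\newcommand{\done}[1]{\hfill$\square$[#1]\medskip}

\begin{document}

\title{Full faithfulness of geometric Whittaker coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gaitsgory's conjecture that the extended Whittaker coefficient functor on $\DMod(\Bun_G)$ is fully faithful, for every connected reductive group $G$. The theorem holds with arbitrary level structure and arbitrary twisting. In particular, the usual Whittaker coefficient functor is fully faithful on cuspidal objects in this generality. The proof is uniform in $G$ and does not use Langlands duality. It reduces the conjecture to the vanishing of certain Poincar\'e series attached to non-regular nilpotent orbits, and proves this vanishing by convolution with tilting sheaves.
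\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the Whittaker expansion of automorphic D-modules. We prove that this expansion is a fully faithful functor for every reductive group. The theorem has three features worth pointing out:
\begin{itemize}
\item it settles a conjecture of Gaitsgory, the one that the automorphic gluing theorem of Beraldo and Chen \cite{BC} was designed to avoid;
\item it allows any ramification and any quantum parameter, so it covers many situations in which no Langlands equivalence is known;
\item its proof stays on the automorphic side, and uses neither the dual group nor any case of the geometric Langlands conjecture.
\end{itemize}

\subsection{Statement of the main result}

Let $k$ be an algebraically closed field of characteristic zero and $X$ a smooth connected projective curve over $k$, with function field $F$. Let $G$ be a connected reductive group, $T\subseteq B$ a maximal torus and a Borel subgroup, and $N$ the unipotent radical of $B$.

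Fix an effective divisor $D$ on $X$, and let $\Bun=\Bun_{G,D}$ be the stack of $G$-bundles trivialized along $D$. Fix also a \emph{twisting} $\kappa$, by which we mean a $k$-linear combination of line bundles $\cP\mapsto\det R\Gamma(X,V_\cP)$ attached to representations $V$ of $G$. We write $\DMod_\kappa(\Bun)$ for the DG category of $\kappa$-twisted D-modules.

Consider the prestack of triples $(\cP,\cP_B,\chi)$, where $\cP\in\Bun$, $\cP_B$ is a generic reduction of $\cP$ to $B$, and $\chi$ is a possibly degenerate character of $N(\mathbb A)$ trivial on $N(F)$. The \emph{extended Whittaker category} $\Whit_\kappa(G,\ext)$ consists of the twisted D-modules on this prestack that are $N(\mathbb A)$-equivariant against $\chi$. Pullback followed by averaging defines a functor
\[
\coeff_{\ext}:\DMod_\kappa(\Bun)\longrightarrow\Whit_\kappa(G,\ext).
\]
It imitates the operator $\phi\mapsto\int_{N(F)\backslash N(\mathbb A)}\phi(ng)\chi(n)^{-1}dn$. The definitions are recalled in \S\ref{ssec-av}.

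\begin{thm}\label{thm-main}
For all $G$, $X$, $D$ and $\kappa$, the functor $\coeff_{\ext}$ is fully faithful.
\end{thm}

For $D=0$ and $\kappa=0$ this is \cite[Conjecture 8.2.9]{Ga15}, restated in \cite{Be19} and in \cite[\S1.3]{BC}. Let $\coeff$ denote the restriction of $\coeff_{\ext}$ to the open locus of non-degenerate characters.

\begin{cor}\label{cor-cusp}
Let $\cF_1,\cF_2\in\DMod_\kappa(\Bun)$, with $\cF_2$ cuspidal. Then
\[
\Hom(\cF_1,\cF_2)\longrightarrow\Hom(\coeff\cF_1,\coeff\cF_2)
\]
is an isomorphism. In particular, $\coeff$ is fully faithful on cuspidal objects.
\end{cor}

\begin{rem}
The analogous statement for automorphic functions is false, because there are non-generic cusp forms. The step of our proof with no function-theoretic counterpart is Section \ref{sec-critical}, where a complex is shown to vanish by showing that it lies in arbitrarily negative degrees.
\end{rem}

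\begin{rem}
We do not describe the essential image of $\coeff_{\ext}$, and we do not prove a ramified or quantum Langlands equivalence. We treat only D-modules in characteristic zero.
\end{rem}

\subsection{Earlier work}

Gaitsgory's outline \cite{Ga15} reduces the geometric Langlands conjecture to a list of more tractable statements and two conjectures. One of the two is the unramified, untwisted case of Theorem \ref{thm-main}. Beraldo \cite{Be19} proved it for $GL_n$ and $PGL_n$ using the mirabolic subgroup. The other concerns generic opers; see \cite{Ar,BKS} for related results.

The unramified geometric Langlands conjecture was later proved by a different route \cite{GLC}. The case $D=0$, $\kappa=0$ of our theorem can presumably be extracted from that equivalence and the gluing theorems, although we know of no written account. The unramified quantum equivalence for simple groups at irrational level is the subject of \cite{OAI}.

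F{\ae}rgeman and Raskin \cite{FR} proved that $\coeff$ is conservative on tempered objects for $D=0$ and $\kappa=0$. Bogdanova \cite{Bo} proved non-vanishing of the Whittaker coefficients of unramified cuspidal twisted D-modules for adjoint groups. These results detect objects, whereas Corollary \ref{cor-cusp} recovers all morphisms. None of the results mentioned in this subsection is used below.

\subsection{The method}

By Fourier transform, the theorem says that averaging over $[N,N](\mathbb A)$ does not change the Poincar\'e series of an automorphic D-module. The error is built from functors $\Phi_x(\cC)$. Here $x$ is a dominant real coweight, $\fg_j(x)$ is the corresponding grading of $\fg=\operatorname{Lie}G$, and $\cC$ is a coefficient system. The functor takes the Fourier coefficients along $\fg_{\geq1}(x)$ with character in $\fg_{-1}(x)$, weighs them by $\cC$, and sums over rational points.

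\begin{strategy}
We show that $\Phi_x(\cC)=0$ whenever $\cC$ vanishes on the characters that are conjugate to a sum of negative simple root vectors. There are three steps.

First, the set of $x$ at which this fails is compact. So, if it is non-empty, it has a point of maximal norm.

Second, the contribution of a nilpotent element $f\in\fg_{-1}(x)$ can be moved to a point of larger norm, unless $2x$ is neutral for $f$ and the reductive centralizer of $f$ is a finite extension of a torus.

Third, in the remaining case the sum over rational points has bounded cohomological amplitude, while the sheaf being summed has no cohomology. The latter holds because the group of averaging has smaller dimension than $N$.
\end{strategy}

Several ideas come from elsewhere. Moving $x$ while keeping $f$ fixed is the method used for automorphic functions by Gomez, Gourevitch and Sahi \cite{GGS} and in \cite{GGKPS}. The direction of motion comes from the Jacobson--Morozov theorem, as in Kempf's theory of instability \cite{Ke}. Proposition \ref{prop-special} extends the blow-up argument of \cite{Be19}. Playing affineness against infinite connectivity is the mechanism of Beraldo's Ramanujan theorem \cite{Be21}. Deducing t-exactness of a convolution functor from a comparison of $!$- and $*$-extensions follows \cite{Ra,FR}, where the kernels are clean rather than tilting.

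\subsection{Structure of the paper}

In Section \ref{sec-prelim} we recall generic maps, averaging and Fourier transform. In Section \ref{sec-pieces} we state the vanishing theorem for $\Phi_x(\cC)$ and deduce Theorem \ref{thm-main}. Section \ref{sec-chamber} contains the first two steps of the strategy, and Section \ref{sec-critical} contains the third.

\section{Preliminaries}\label{sec-prelim}

\subsection{Conventions}

Pullbacks, restrictions, fibers and tensor products of D-modules are taken in the $!$-sense. Complexes are graded cohomologically, and $\omega$ and the exponential D-module $\exp$ have fibers in degree $0$. On a prestack over $\Bun$, D-modules are twisted by $\kappa$, and we omit $\kappa$ from the notation.

A \emph{point} of a prestack is a point with values in an algebraically closed extension of $k$. A D-module whose fibers at all points vanish is zero. Our constructions commute with extension of scalars, so when working at one point we assume that it is a $k$-point. By Tsen's and Steinberg's theorems \cite{St}, torsors over $F$ under connected linear groups are trivial, and connected reductive groups over $F$ are quasi-split.

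We use three standard estimates.
\begin{itemize}
\item[(T1)] Direct image along an affine morphism is right t-exact.
\item[(T2)] Let $f:Z_1\to Z_2$ be a morphism of stacks smooth over a scheme $S$, of relative dimensions $d_1$ and $d_2$. Then $f^![d_2-d_1]$ is right t-exact. (On charts, factor $f$ through its graph.)
\item[(T3)] If all fibers of a D-module on a scheme of finite type lie in degrees $\leq0$, then so do the D-module itself and its de Rham cohomology. (Use the Cousin filtration and (T1).)
\end{itemize}

\subsection{Generic maps}

A \emph{domain} is an open subset of $X\times S$ that meets every fiber over $S$. For a stack $\mathsf Y$, let $\Gen(\mathsf Y)$ be the prestack whose $S$-points are maps from a domain to $\mathsf Y$, up to shrinking the domain. This construction commutes with fiber products. For a $G$-variety $Y$, put
\[
\Bun^Y:=\Bun\times_{\Gen(\mathbb BG)}\Gen(Y/G).
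\]
It classifies $\cP\in\Bun$ together with a generic section of $Y_\cP$. We recall two facts.

\begin{itemize}
\item[(G1)] $\Gen$ sends open and closed embeddings to open and closed embeddings, and projective morphisms to pseudo-proper ones \cite[\S3]{Ba}. For a pseudo-proper morphism, pullback has a left adjoint, which satisfies base change and the projection formula \cite[\S1.5]{GaAB}. Factoring a quasi-projective morphism $f$ as an open embedding followed by a projective morphism, we get a continuous direct image $f_*$ along $\Gen(f)$. It is compatible with composition, base change and the projection formula. For projective $f$ it is left adjoint to $f^!$.
\item[(G2)] $\Gen(\mathbb A^n)$ and $\Gen(\mathbb P^n)$ are homologically contractible \cite{Ga13,Ba}.
\end{itemize}

By (G2), pullback along $\Gen$ of a tower of torsors under vector bundles is fully faithful. Writing $\mathbb A^n=\mathbb P^n\setminus\mathbb P^{n-1}$, we also get
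\begin{equation}\label{eq-cell}
\big(\Gen(\mathbb A^n)\to\operatorname{pt}\big)_*\,\omega\simeq0\qquad\text{for }n>0.
\end{equation}
By (T3) and base change, the functors $f^!$ and $f_*$ preserve the property of having all fibers in degrees $\leq0$.

\begin{lem}\label{lem-flag}
Let $f$ be a smooth projective morphism whose fiber over any $F$-point, after any extension of $k$, is the variety of Borel subgroups of a connected reductive group over $F$. Then $f_*f^!\to\Id$ is an isomorphism.
\end{lem}

\pf By the projection formula, it suffices to show that $f_*\omega\to\omega$ is an isomorphism on fibers. The group is quasi-split, so its flag variety has a Bruhat stratification over $F$. The strata that have rational points are affine spaces, and exactly one of them is a point. Now apply \eqref{eq-cell}.
\done{Lemma \ref{lem-flag}}

\subsection{Averaging}\label{ssec-av}

Fix a non-zero rational one-form $\eta$ on $X$. It serves only to trivialize the canonical bundle $\Omega_X$ generically.

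Let $Q$ be a standard parabolic, $U$ a normal unipotent subgroup of $Q$, and $W$ a $Q$-stable subspace of $\Hom(U,\Ga)$. Put $\cZ=\Bun^{G\times^QW}$. An $S$-point $b$ of $\cZ$ consists of $\cP\in\Bun(S)$, a reduction $\cP_Q$ over a domain, and a section $\chi$ of $W_{\cP_Q}$. Let $U_b$ be the twist of $U$ by $\cP_Q$. Using $\eta$, we view $\chi$ as a generically defined homomorphism $U_b\to\Omega_X$.

\begin{defn}
A \emph{lattice} for $b$ is a smooth group scheme $\cU$ over $X\times S$, filtered by normal subgroups with vector bundles as subquotients, together with a homomorphism to the automorphism group of $\cP$ and its level structure that identifies $\cU$ with $U_b$ over some domain.

It is \emph{adapted} if $\chi$ extends to $\cU\to\Omega_X$. It is \emph{small} if the filtration can be chosen central, with subquotients having no non-zero sections on the fibers of $X\times S\to S$.
\end{defn}

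\'Etale locally on $S$, the bundle $\cP_Q$ is trivial off a relative divisor $E$, by \cite{DS}. The \emph{congruence lattice} $\exp(\operatorname{Lie}U\otimes\mathcal O(-nE))$, for $E$ and $n$ large, is then small, adapted, and contained in any given lattice. Suppose that $\cP_Q$ and $\chi$ are regular along $\{s\}\times S$, where $s\notin D\cup\operatorname{div}\eta$. Then $E$ can be taken disjoint from $\{s\}\times S$.

Let $q:\Bun_\cU\to S$ be the moduli stack of $\cU$-torsors. It is a tower of torsors under vector bundle stacks. If $\cU$ is small, then $q$ is smooth and affine. Twisting $b$ by a torsor defines a map
\[
\act:\Bun_\cU\to\cZ .
\]
If $\cU$ is adapted, we also have a function $\chi:\Bun_\cU\to H^1(X,\Omega_X)=\mathbb A^1$. The twisting $\act^*\kappa$ is canonically pulled back from $S$, because Kac--Moody extensions split canonically over unipotent loop groups.

\begin{defn}
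An object $\cM\in\DMod(\cZ)$ is \emph{$(U,\chi)$-equivariant} if $\act^!\cM\otimes\exp(-\chi)$ is pulled back from $S$, for every $b$ and every adapted lattice. We write $\DMod(\cZ)^{U,\chi}$ for the full subcategory of such objects. We drop $\chi$ from the notation when $W=0$.
\end{defn}

The inclusion of this subcategory has a continuous right adjoint, given by
\begin{equation}\label{eq-av}
b^!\Av^{U,\chi}\cM=q_*\big(\act^!\cM\otimes\exp(-\chi)\big)[-2\dim q].
\end{equation}
Indeed, for $\cU'\subseteq\cU$ the map $\Bun_{\cU'}\to\Bun_\cU$ is smooth with affine spaces as fibers. So the right side is independent of the adapted lattice, and it commutes with base change in $S$. The resulting object is equivariant, because twisting $\cU$ by a torsor does not change $\Bun_\cU$. The counit is that of the adjunction $(q^*,q_*)$, restricted to the trivial torsor.

The functor $\Av^{U,\chi}$ commutes with pullback to a smaller parabolic $Q$, or to a smaller subspace $W$.

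\begin{rem}
In \cite{Ga15,Be19} equivariance is expressed through loop groups. On the open locus where the generic data are regular at a point $s$, one asks for equivariance under the loop group of $U$ at $s$. This is the same condition: $\cU$-torsors are trivial on $X\setminus s$, so $\Bun_\cU$ is a double quotient of that loop group by unipotent subgroups.
\end{rem}

For $Q=B$, $U=N$ and $W=\Hom(N,\Ga)$, the category $\DMod(\cZ)^{N,\chi}$ is $\Whit_\kappa(G,\ext)$. The functor $\coeff_{\ext}$ is pullback from $\Bun$ followed by $\Av^{N,\chi}$. An object of $\DMod(\Bun)$ is \emph{cuspidal} if, for every proper standard parabolic $Q$ with unipotent radical $N_Q$, its pullback to $\Bun^{G/Q}$ is killed by $\Av^{N_Q}$.

\begin{lem}\label{lem-irrelevant}
If a point $b$ of $\cZ$ has a lattice $\cU$ that is not adapted, then every $(U,\chi)$-equivariant object has zero fiber at $b$.
\end{lem}

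\pf Compute \eqref{eq-av} with an adapted lattice $\cU'\subseteq\cU$. The map $\act$ factors through $\Bun_\cU$. Each fiber of $\Bun_{\cU'}\to\Bun_\cU$ is a homogeneous space for the jets of (a twist of) $\cU$ at finitely many points. On it, the function $\chi$ transforms by the sum of the residues of $\chi$. This character is non-trivial, since $\chi$ has a pole. Hence the direct image of $\exp(-\chi)$ to $\Bun_\cU$ vanishes.
\done{Lemma \ref{lem-irrelevant}}

\subsection{Fourier inversion}

Let $U_1\subseteq U$ be normal in $Q$, with $A=U/U_1$ abelian, and assume that $W$ contains $A^*=\Hom(A,\Ga)$. Let $W_1=W/A^*\subseteq\Hom(U_1,\Ga)$, and let $r:\cZ\to\cZ_1=\Bun^{G\times^QW_1}$ be the projection. The following lemma is a form of the Fourier transform used in \cite{Be19}.

\begin{lem}\label{lem-fourier}
We have:
\begin{itemize}
\item[(1)] $r_*\circ\Av^{U,\chi}\circ\,r^!\simeq\Av^{U_1,\chi}$.
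\item[(2)] If $W_1=0$, then $r_*$ and $\Av^{U,\chi}\circ\,r^!$ are inverse equivalences between $\DMod(\cZ)^{U,\chi}$ and $\DMod(\cZ_1)^{U_1}$. Objects supported on $\chi=0$ correspond to $U$-equivariant objects.
\end{itemize}
\end{lem}

\pf Let $b$ be an $S$-point of $\cZ_1$. Locally on $S$, lift its character to a generic section $\chi_0$ of $W$, and choose a congruence lattice $\cU$ adapted to $\chi_0$. Let $\cU_1$ and $\cU_A$ be the induced lattices in $U_1$ and $A$. Then $\mathsf E=\Bun_{\cU_A}$ is a vector bundle over $S$, and the zero fiber of $\Bun_\cU\to\mathsf E$ is $\Bun_{\cU_1}$.

The fiber of $r$ over $b$ is $\chi_0+\Gen(A^*)$. By Serre duality, $\cU$ is adapted exactly on the closed subprestack $\chi_0+\mathsf E^\vee$. By Lemma \ref{lem-irrelevant}, equivariant objects are supported there.

Let $\cM_{\mathsf E}$ be the direct image to $\mathsf E$ of $\act^!\cM\otimes\exp(-\chi_0)[-2\dim q]$. By \eqref{eq-av}, the restriction of $\Av^{U,\chi}r^!\cM$ to $\chi_0+\mathsf E^\vee$ is the Fourier transform of $\cM_{\mathsf E}$. Its direct image to $S$ is therefore the restriction of $\cM_{\mathsf E}[2\operatorname{rk}\mathsf E]$ to the zero section. This is formula \eqref{eq-av} for $\Av^{U_1,\chi}\cM$.

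For (2), take $\chi_0=0$ and let $\cN\in\DMod(\cZ)^{U,\chi}$. By equivariance, $\act^!r_*\cN$ is the pullback from $\mathsf E$ of the inverse Fourier transform of $\cN|_{\mathsf E^\vee}$. Hence $r_*\cN$ is $U_1$-equivariant and $\Av^{U,\chi}r^!r_*\cN\simeq\cN$. Moreover, $r_*\cN$ is constant along $\mathsf E$ if and only if $\cN$ is supported on the zero section.

These are the canonical isomorphisms of Fourier inversion. They are compatible with base change in $S$, with shrinking $\cU$ and with changing $\chi_0$, so they glue.
\done{Lemma \ref{lem-fourier}}

\section{Poincar\'e series attached to a grading}\label{sec-pieces}

\subsection{The vanishing theorem}

Let $\fa$ be the real span of the coroots, with the norm given by the Killing form, and let $\fa^+$ be the closed dominant chamber. For $x\in\fa^+$, let $\fg_j(x)$ be the $j$-eigenspace of $x$ on $\fg$. Define subgroups $L_x,U_x\subseteq P_x$ and a representation $V_x$ of $L_x$ by
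\[
\operatorname{Lie}P_x=\fg_{\geq0}(x),\qquad\operatorname{Lie}L_x=\fg_0(x),\qquad\operatorname{Lie}U_x=\fg_{\geq1}(x),\qquad V_x=\fg_{-1}(x).
\]
Thus $P_x$ is a standard parabolic with Levi subgroup $L_x$. The Killing form identifies $V_x$ with the space of characters of $U_x$ that vanish on $\fg_{>1}(x)$. The group $L_x$ has finitely many orbits on $V_x$, by \cite{Vi}.

\begin{constr}
Put $\cZ_x=\Bun^{G\times^{P_x}V_x}$, let $p_x:\cZ_x\to\Bun$ be the projection, and set $\coeff_x=\Av^{U_x,\chi}\circ\,p_x^!$. There is a natural map $\cZ_x\to\Gen(V_x/L_x)$. For an untwisted D-module $\cC$ on $\Gen(V_x/L_x)$, define an endofunctor of $\DMod(\Bun)$ by
\[
\Phi_x(\cC):\cF\mapsto p_{x,*}\big(\coeff_x\cF\otimes\cC\big).
\]
\end{constr}

\begin{defn}
An element of $V_x$ is \emph{standard} if it is $L_x$-conjugate to an element of
\[
\bigoplus_{\alpha\ \mathrm{simple},\ \alpha(x)=1}\fg_{-\alpha}.
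\]
A D-module $\cC$ on $\Gen(V_x/L_x)$ is \emph{admissible} if its fibers lie in degrees $\leq0$ and vanish at all standard points.
\end{defn}

\begin{thm}\label{thm-vanishing}
If $x\in\fa^+$ and $\cC$ is admissible, then $\Phi_x(\cC)\simeq0$.
\end{thm}

This is proved in Sections \ref{sec-chamber} and \ref{sec-critical}.

\subsection{Deducing the main theorem}\mbox{}

\pfof{Theorem \ref{thm-main}} Let $\pi:\Bun^{G/B}\to\Bun$ be the projection. Let $N_m\subseteq N$ be generated by the root subgroups of height $\geq m$, so that $N_2=[N,N]$. Put
\[
\Pi_m=\pi_*\circ\Av^{N_m}\circ\,\pi^!.
\]
For $m\gg0$ we have $N_m=1$, so $\Pi_m\simeq\Id$ by Lemma \ref{lem-flag}.

Let $m\geq2$ and $x=\check\rho/m$. Then $P_x=B$, $U_x=N_m$ and $V_x=(N_m/N_{m+1})^*$. By Lemma \ref{lem-fourier}, the cone of $\Pi_m\to\Pi_{m+1}$ is $\Phi_x(j_*\omega)$, where $j$ is the embedding of the locus $\chi\neq0$. No simple root takes the value $1$ on $x$, so $0$ is the only standard element. Hence $j_*\omega$ is admissible, and the cone vanishes by Theorem \ref{thm-vanishing}.

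It follows that $\Pi_2\to\Id$ is an isomorphism. This map is the counit of the adjunction between $\pi_*$ and
\[
\Av^{N_2}\circ\,\pi^!:\DMod(\Bun)\to\DMod(\Bun^{G/B})^{N_2}.
\]
So the latter functor is fully faithful. Its composition with the equivalence of Lemma \ref{lem-fourier}(2), for $N_2\subseteq N$, is $\coeff_{\ext}$.
\done{Theorem \ref{thm-main}}

\pfof{Corollary \ref{cor-cusp}} Let $\alpha$ be a simple root and $Q$ the corresponding maximal parabolic. On the locus where the $\alpha$-component of $\chi$ vanishes, $\Av^{N,\chi}$ factors through $\Av^{N_Q}$. Hence $\coeff_{\ext}\cF_2$ restricts to zero there. It is therefore the direct image of $\coeff\cF_2$ from the non-degenerate locus. The claim follows from Theorem \ref{thm-main} by adjunction.
\done{Corollary \ref{cor-cusp}}

\section{Moving in the dominant chamber}\label{sec-chamber}

Call $x\in\fa^+$ \emph{good} if Theorem \ref{thm-vanishing} holds at $x$, for all $k$, $X$, $D$, $\kappa$ and $\cC$. This depends only on the facet of $x$ for the finite arrangement of hyperplanes $\beta=0$ and $\beta=1$, where $\beta$ runs through the positive roots.

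\subsection{Specialization}\label{ssec-special}

Fix $x\in\fa^+$ and write $L=L_x$ and $V=V_x$. Let $z\in\fa$ be dominant for $L$, and put $y=x+\epsilon z\in\fa^+$ with $\epsilon>0$ small. Then $Q=P_y\cap L$ is a standard parabolic of $L$, with Levi subgroup $L_y$. Let $W=V^{z\geq0}$ be the sum of the non-negative eigenspaces of $z$ on $V$. We have $V_y=V^{z=0}$, and a diagram
\[
V_y/L_y\xleftarrow{\ r\ }W/Q\xrightarrow{\ \mu\ }V/L
\]
in which $\mu$ is projective.

\begin{prop}\label{prop-special}
Let $\cC'$ be a D-module on $\Gen(V_y/L_y)$. Then
\[
\Phi_y(\cC')\simeq\Phi_x(\mu_*r^!\cC').
\]
If $\cC'$ is admissible, then so is $\mu_*r^!\cC'$.
\end{prop}

\pf Put $\cZ=\Bun^{G\times^{P_y}W}$. The map $\cZ\to\cZ_x$ is a base change of $\Gen(\mu)$. So $\Phi_x(\mu_*r^!\cC')(\cF)$ is the direct image to $\Bun$ of $\coeff_x\cF|_\cZ\otimes r^!\cC'$.

We have $U_y\subseteq U_x$, and $(U_x/U_y)^*=V^{z>0}$ is the kernel of $W\to V_y$. By Lemma \ref{lem-fourier}(1), the direct image of $\coeff_x\cF|_\cZ$ to $\cZ_y$ is $\coeff_y\cF$. The first claim follows from the projection formula.

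For the second claim, we must compute the fiber of $\mu_*r^!\cC'$ at a standard point. Such a point is represented by a standard element $f\in V(F)$. The spaces $\fg_{-\alpha}$, for $\alpha$ simple with $\alpha(x)=1$, are the highest weight lines of distinct irreducible summands of $V$. So the non-zero components of $f$ define an $F$-point of a partial flag variety of $L$. Since $L(F)$ acts transitively on such points, we may assume that
\[
f\in\bigoplus_{\alpha\ \mathrm{simple},\ \alpha(x)=1}\fg_{-\alpha}\otimes F .
\]
In particular, $N_L=N\cap L$ fixes $f$.

The fiber of $\mu$ over $f$ is $\{gQ\in L/Q:g^{-1}f\in W\}$. It is stable under $N_L$, hence is a union of Schubert cells $C_w=N_LwQ/Q$. The map $C_w\to W/Q$ is isomorphic to the constant map with value $w^{-1}f$. So $r^!\cC'$ is constant on $\Gen(C_w)$, and by \eqref{eq-cell} the cells of positive dimension contribute zero.

The remaining cell is the base point, which occurs if $f\in W$. It contributes the fiber of $\cC'$ at the projection of $f$ to $V_y$. This projection is standard, so that fiber vanishes.
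\done{Proposition \ref{prop-special}}

\begin{cor}\label{cor-open}
The set of good points is open in $\fa^+$.
\end{cor}

\subsection{Passing to a Levi subgroup}

\begin{prop}\label{prop-levi}
Assume Theorem \ref{thm-vanishing} for groups of smaller semisimple rank. If $\alpha(x)>1$ for some simple root $\alpha$, then $x$ is good.
\end{prop}

\pf Let $Q=MN_Q$ be the maximal parabolic attached to $\alpha$. We use a superscript $M$ for the objects attached to $M$ and $x$. All roots of $N_Q$ are $>1$ on $x$. Hence $P_x\subseteq Q$ and $U_x=U_x^MN_Q$, while $L_x$, $V_x$ and the standard elements are the same for $G$ and $M$.

The map $p_x$ factors through $p':\cZ_x\to\Bun^{G/Q}$. It suffices to show that $p'_*(\coeff_x\cF\otimes\cC)$ has zero fibers. At a point, a generic $Q$-reduction extends to all of $X$. We may change the trivialization along $D$ by an element of $G(\mathcal O_D)$, since this only replaces $\cF$ by a translate. So we may assume that the point is in the image of $\iota:\Bun_{Q,D}\to\Bun^{G/Q}$.

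Let $\mathsf q:\Bun_{Q,D}\to\Bun_{M,D}$ be the projection. The restriction of $\kappa$ to $\Bun_{Q,D}$ is the pullback of a twisting of the same kind on $\Bun_{M,D}$. Put
\[
\cF_M=\mathsf q_*(\cF|_{\Bun_{Q,D}})[-2\dim\mathsf q].
\]

The base change of $\cZ_x$ along $\iota$ is $\Bun_{Q,D}\times_{\Bun_{M,D}}\cZ_x^M$. Take an $S$-point of it, and an adapted lattice $\cU^M$ for its image in $\cZ^M_x$. The preimage $\cU$ of $\cU^M$ in the automorphism group of the $Q$-bundle with level structure is an adapted lattice for $U_x$. Moreover,
\[
\Bun_\cU\simeq\Bun_{\cU^M}\times_{\Bun_{M,D}}\Bun_{Q,D}.
\]
By \eqref{eq-av} and base change, $\coeff_x\cF$ restricts to the pullback of $\coeff_x^M\cF_M$. Therefore
\[
\iota^!p'_*(\coeff_x\cF\otimes\cC)\simeq\mathsf q^!\,\Phi_x^M(\cC)(\cF_M)\simeq0 .
\]
\done{Proposition \ref{prop-levi}}

\subsection{Moving away from the origin}

Let $x\in\fa^+$ be rational, and let $\OO\subseteq V=V_x$ be a non-standard orbit of $L=L_x$. Choose $f\in\OO$. By the graded Jacobson--Morozov theorem, $f$ belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\fg_1(x)$ and $h\in\fg_0(x)$. The stabilizer $L^f$ is the semidirect product of the centralizer of the triple in $L$, which is reductive, and a unipotent group on whose Lie algebra $h$ has negative weights.

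\begin{defn}
The orbit $\OO$ is \emph{critical} if $h=2x$ and the identity component of $L^f$ is a torus.
\end{defn}

Let $\cC$ be admissible, with zero fibers outside $\Gen(\OO/L)$. In this case we say that $\cC$ \emph{lives on} $\OO$.

\begin{prop}\label{prop-outward}
Suppose that $\OO$ is not critical. Then there are $y=x+\epsilon z$ as in \S\ref{ssec-special}, with $\|y\|>\|x\|$, and an admissible $\cC'$ for $y$, such that $\cC\simeq\mu_*r^!\cC'$.
\end{prop}

\pf We choose a non-zero rational cocharacter $z$ of $L$ that centralizes the triple, as follows.
\begin{itemize}
\item[(a)] If $h\neq2x$, let $z=x-h/2$.
\item[(b)] If $h=2x$, then $R=L^f$ is reductive and $R^\circ$ is not a torus. Choose a Borel subgroup and a maximal torus of $R^\circ$, and let $z$ be the sum of the positive coroots.
\end{itemize}
After conjugating by $L$, we may assume that $z$ lies in $\fa$ and is dominant for $L$. Since $z$ centralizes the triple, it is orthogonal to $h=[e,f]$. So $(z,x)=\|z\|^2$ in case (a), and $(z,x)=0$ in case (b). In both cases $\|y\|>\|x\|$.

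We have $f\in V_y$. Put $\OO'=L_y\cdot f$. This orbit is not standard, because a standard element of $V_y$ is standard in $V$.

In both cases $h$ has weights $\leq0$ on $\fg_0(x)^{z>0}$. By $\mathfrak{sl}_2$-theory, $\ad f:\fg_0(x)^{z>0}\to V^{z>0}$ is surjective. So the orbit of $f$ under the unipotent radical $N_Q$ of $Q$ is open in $f+V^{z>0}$. It is also closed, being an orbit of a unipotent group in an affine variety. Hence the preimage of $\OO'$ in $W$ is the single orbit $Q\cdot f$. Over $\OO'$, the diagram of \S\ref{ssec-special} becomes
\[
\mathbb BL_y^f\xleftarrow{\ r\ }\mathbb BQ^f\xrightarrow{\ \mu\ }\mathbb BL^f,\qquad Q^f=L_y^f\ltimes N_Q^f .
\]

The section $\mathbb BL_y^f\to\mathbb BQ^f$ of $r$ is a tower of torsors under vector bundles. By (G2), pullback along $\Gen$ of this section is fully faithful. It is also left inverse to $r^!$. So $r^!$ is an equivalence, and $\mu^!\cC\simeq r^!\cC'$, where $\cC'$ is the restriction of $\cC$ along the section. We extend $\cC'$ by direct image to $\Gen(V_y/L_y)$. It is admissible.

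It remains to see that $\mu_*\mu^!\cC\simeq\cC$ for $\mu:\mathbb BQ^f\to\mathbb BL^f$. In case (a), we have $z=-h/2$ as operators on $\fg_0(x)$. The description of $L^f$ then shows that $L^f\subseteq Q$, so $\mu$ is an isomorphism.

In case (b), every component of $R$ contains an element that normalizes the chosen Borel subgroup and torus, and hence fixes $z$. So $L^f/Q^f$ is the flag variety of $R^\circ$, and Lemma \ref{lem-flag} applies.
\done{Proposition \ref{prop-outward}}

The critical orbits are handled by the following result, proved in Section \ref{sec-critical}.

\begin{thm}\label{thm-critical}
If $\OO$ is critical and $\cC$ lives on $\OO$, then $\Phi_x(\cC)\simeq0$.
\end{thm}

\subsection{Proof of Theorem \ref{thm-vanishing}}

We argue by induction on the semisimple rank. Suppose that the set of points that are not good is non-empty. It is a union of facets. It is closed by Corollary \ref{cor-open}, and bounded by Proposition \ref{prop-levi}. Hence it has a point $x$ of maximal norm, which is a vertex and thus rational.

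Let $\cC$ be admissible for $x$. Stratifying $V_x$ by orbits, we write $\cC$ as an iterated extension of admissible objects, each living on one non-standard orbit. For a critical orbit, $\Phi_x$ of the corresponding object vanishes by Theorem \ref{thm-critical}. For any other orbit, it has the form $\Phi_y(\cC')$ with $\cC'$ admissible and $\|y\|>\|x\|$, by Propositions \ref{prop-special} and \ref{prop-outward}. This vanishes because $y$ is good. So $x$ is good, a contradiction.
\done{Theorem \ref{thm-vanishing}}

\section{The critical orbits}\label{sec-critical}

In this section we prove Theorem \ref{thm-critical}. We drop the subscript $x$ from $P$, $L$, $U$, $V$ and $p$. Let $R=L^f$, and let $N_P$ be the unipotent radical of $P$, with Lie algebra $\mathfrak n_P$.

Note that $U\neq N$. Otherwise every simple root would be $\geq1$ on $x$, and every element of $V$ would be standard.

Put
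\[
Y=G\times^P\OO=G/RN_P,\qquad\cY=\Bun^Y,\qquad\cM=(\coeff_x\cF\otimes\cC)|_\cY .
\]
We must show that $p_*\cM\simeq0$. Since $\cF=\colim_i\tau^{\leq i}\cF$ and our functors are continuous, we may assume that $\cF$ lies in degrees $\leq0$.

In \S\ref{ssec-Y} we embed $Y$ in a representation. In \S\ref{ssec-poles} we confine the poles of the generic sections to a fixed set, which produces an ind-algebraic stack with a t-structure. In \S\ref{ssec-amplitude} we bound the amplitude of $p_*$. In \S\S\ref{ssec-tilting}--\ref{ssec-nocoh} we show that $\cM$ has no cohomology there.

\subsection{The variety $Y$}\label{ssec-Y}

Since $h=2x$, the grading $\fg_j=\fg_j(x)$ is indexed by $\frac12\mathbb Z$. Define an $L$-equivariant polynomial map
\[
\delta:V\to(\det\mathfrak n_P)^{\otimes-2},\qquad\delta(\chi)=\prod_{j>0}\det\big((\ad\chi)^{2j}:\fg_j\to\fg_{-j}\big).
\]
By $\mathfrak{sl}_2$-theory, $\delta(f)\neq0$. If $\delta(\chi)\neq0$, then the factor with $j=1$ shows that $[\fg_0,\chi]=V$, so the orbit of $\chi$ is open. Hence $\OO=\{\delta\neq0\}$.

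Let $\mathsf V_0$ be the irreducible representation of $G$ with highest weight line $(\det\mathfrak n_P)^{\otimes2}$. The stabilizer of this line is $P$. The formula $v(g,\chi)=g\cdot\delta(\chi)^{-1}$ defines a $G$-equivariant affine morphism
\[
v:Y\to\mathsf V_0\setminus0 .
\]

\begin{lem}\label{lem-phi}
There is a $G$-equivariant embedding $Y\hookrightarrow\mathsf V=\mathsf V_0\oplus\mathsf V_1$ into a representation, with first component $v$, and a non-zero function $\varphi$ on the closure $\overline Y$, such that:
\begin{itemize}
\item[(1)] $Y=\overline Y\setminus\{v=0\}$;
\item[(2)] $\varphi(nb\cdot\sigma)=\nu(b)^{-1}\varphi(\sigma)$ for $n\in N$, $b\in T$ and $\sigma\in\overline Y$, where $\nu$ is a regular dominant weight;
\item[(3)] the open set $Y_\varphi=\{\varphi\neq0\}$ is contained in $Y$ and maps to the open $B$-orbit of $G/P$;
\item[(4)] there is a $B$-equivariant morphism $\psi:Y_\varphi\to B/T\simeq N$.
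\end{itemize}
\end{lem}

\pf Consider the irreducible representation of $G$ of highest weight $2\rho$. Its $N_P$-invariants form the tensor product of $\det\mathfrak n_P$ and the irreducible representation of $L$ of highest weight $2\rho_L$.

The torus $R^\circ$ acts trivially on $\det\mathfrak n_P$, because it fixes $\delta(f)$. It has a non-zero fixed vector in the second factor, because $2\rho_L$ is in the root lattice of $L$. A matrix coefficient thus gives a non-zero highest weight vector of weight $2\rho$ in $\mathcal O(G/R^\circ N_P)$. The product of its translates under $R/R^\circ$ is a highest weight vector $\varphi_0\in\mathcal O(Y)$ of regular weight.

Since $v$ is affine, finitely many functions on $Y$ define, together with $v$, a closed embedding into $(\mathsf V_0\setminus0)\times\mathsf V_1$. We take their span to be $G$-stable and to contain $\varphi_0$. This gives (1).

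Let $\ell$ be a highest weight vector of $\mathsf V_0^*$, and put $\varphi=\varphi_0\cdot(\ell\circ v)$. This gives (2) and (3).

For (4) we use the standard argument for the local structure theorem \cite{BLV,Kn}. Send $\sigma$ to the linear form $\xi\mapsto(\xi\varphi)(\sigma)/\varphi(\sigma)$ on $\fg$. Its restriction to $\operatorname{Lie}B$ is $\nu$. Since $\nu$ is regular, the linear forms with this restriction make up one $B$-orbit, isomorphic to $B/T$.
\done{Lemma \ref{lem-phi}}

\subsection{Confining the poles}\label{ssec-poles}

For an effective divisor $E$, let $\cY_E\subseteq\cY$ be the closed subprestack where the generic section $\sigma$ is a section of $\mathsf V_\cP(E)$ over all of $X$. The sections of $\mathsf V_\cP(E)$ that land in $\overline Y$ away from $E$ form an algebraic stack affine over $\Bun$. Inside it, $\cY_E$ is the open substack where $v(\sigma)$ is not identically zero.

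For a set $\Sigma\subseteq X(k)$, put $\cY_\Sigma=\colim\cY_E$, where $E$ runs through the divisors supported on $\Sigma$. This is a filtered union of algebraic stacks along closed embeddings. So $\DMod(\cY_\Sigma)$ has a t-structure that is right complete and compatible with filtered colimits.

Let $\cM_\Sigma$ be the restriction of $\cM$ to $\cY_\Sigma$. Let $\cM_E$ be its restriction to $\cY_E$, viewed as an object on $\cY_\Sigma$ by direct image. Then $\cM_\Sigma=\colim_E\cM_E$.

\begin{prop}\label{prop-sigma}
Let $\Sigma\subsetneq X(k)$ be infinite and contain the supports of $D$ and $\operatorname{div}\eta$. Then $p_*\cM_\Sigma\simeq0$.
\end{prop}

\pfof{Theorem \ref{thm-critical}} Fix such a $\Sigma$ with infinite complement. For a non-empty finite set $J$, let $\cY^J\subseteq\cY\times X^J$ be the locus of pairs $(\sigma,\underline s)$ such that all poles of $\sigma$ lie in $\Sigma\cup\underline s$. It is a filtered union of closed subprestacks.

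The colimit of the $\cY^J$ over surjections of finite sets is pseudo-proper over $\cY$. Its fiber over a point is the Ran space of finite subsets of $X$ containing a given finite set. This space is homologically contractible \cite[\S3.4.1]{BD}, \cite{Ga13}. Hence $p_*\cM$ is the colimit of the direct images of $\cM|_{\cY^J}$ to $\Bun$.

Now push $\cM|_{\cY^J}$ forward to $\Bun\times X^J$. The restriction of the result to a point $\underline s$ of $X^J$ is, after extension of scalars, $p_*\cM_{\Sigma\cup\underline s}$. This vanishes by Proposition \ref{prop-sigma}.
\done{Theorem \ref{thm-critical}}

\subsection{The direct image has bounded amplitude}\label{ssec-amplitude}

From now on $\Sigma$ is as in Proposition \ref{prop-sigma}. We deduce that proposition from the following one.

\begin{prop}\label{prop-nocoh}
$H^i(\cM_\Sigma)=0$ for all $i$.
\end{prop}

\pfof{Proposition \ref{prop-sigma}} Choose $s_0\in X(k)\setminus\Sigma$. Consider a point $(\cP,\sigma)$ of $\cY_\Sigma$ at which $v(\sigma)$ vanishes at $s_0$. Extend its generic $P$-reduction to a reduction $\cP_P$ over $X$. Since $\delta(\chi)^{-1}$ vanishes at $s_0$, the section $\chi$ of $V_{\cP_P}$ has a pole there. So the congruence subgroup of $U_{\cP_P}$ of level $D$ is a lattice that is not adapted. By Lemma \ref{lem-irrelevant}, the fiber of $\cM$ at this point is zero.

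Thus $\cM_\Sigma$ is the direct image of its restriction to the open locus $\cY_\Sigma^\circ$ where $v(\sigma)(s_0)\neq0$. Locally over $\Bun$, each $\cY_E^\circ$ is a union of $\dim\mathsf V_0$ principal open subsets of a relatively affine stack. By (T1), direct image from $\cY_E^\circ$ to $\Bun$ raises degrees by at most $\dim\mathsf V_0$, independently of $E$.

By Proposition \ref{prop-nocoh}, $\cM_\Sigma\simeq\colim_E\tau^{\leq i}\cM_E$ for every $i$. Hence $p_*\cM_\Sigma$ lies in degrees $\leq i+\dim\mathsf V_0$ for every $i$. On an algebraic stack, such an object is zero.
\done{Proposition \ref{prop-sigma}}

\subsection{Convolution with tilting sheaves}\label{ssec-tilting}

Let $s\in\Sigma$ be outside $D$. Let $O=k[[t]]$ and $K=k((t))$ be the completed local ring and field at $s$, and let $\Gr=G(K)/G(O)$. Let $G_1\subseteq I^+\subseteq G(O)$ be the preimages of $1$ and of $N$ under reduction modulo $t$.

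Put $\Bun'=\Bun_{G,D+s}$, and use a prime for the objects attached to this level. Let $\cH$ classify $\cP'\in\Bun'$ and $\cP\in\Bun$ together with an isomorphism away from $s$. We have maps
\[
\Bun'\xleftarrow{\ \mathsf h'\ }\cH\xrightarrow{\ \mathsf h\ }\Bun,\qquad\cH\to G_1\backslash\Gr .
\]
The difference $\mathsf h'^*\kappa-\mathsf h^*\kappa$ is pulled back from a twisting on $G_1\backslash\Gr$. For a $G_1$-equivariant D-module $\cA$ on $\Gr$ with this twisting, put
\[
\cA\star\cF=\mathsf h'_*(\cA\otimes\mathsf h^!\cF)[-\dim G].
\]
A modification at $s$ changes neither the generic data nor the poles away from $s$. So the same formula defines a functor $\DMod(\cY_\Sigma)\to\DMod(\cY'_\Sigma)$.

Let $\lambda$ be a dominant coweight, and let $\Gr^{\leq\lambda}$ be the closure of $G(O)t^\lambda$ in $\Gr$. Its open $I^+$-orbit is $N(O)t^\lambda$, of dimension $\langle2\rho,\lambda\rangle$. Let $\cH_\lambda\subseteq\cH_{\leq\lambda}\subseteq\cH$ correspond to this orbit and to $\Gr^{\leq\lambda}$.

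\begin{lem}\label{lem-tilting}
There is an $I^+$-equivariant twisted D-module $\cA$ on $\Gr^{\leq\lambda}$, of rank one on the open orbit, such that $\cA\star-$ is t-exact both on $\Bun$ and on $\cY_\Sigma$.
\end{lem}

\pf The $I^+$-orbits $C_w$ are affine spaces, and the twisting is canonically trivial on each of them. Let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of the rank one object on $C_w$. They lie in the heart, and $R\Hom(\Delta_w,\nabla_{w'})$ is $k$ for $w=w'$ and zero otherwise. They are the standard and costandard objects of a highest weight category \cite[\S3]{BGS}.

Let $\cA$ be the tilting object attached to the open orbit \cite{BBM}. It has a finite filtration by objects $\nabla_w$, and another one by objects $\Delta_w$. So it suffices to show that $\nabla_w\star-$ is right t-exact and that $\Delta_w\star-$ is left t-exact.

The first functor is a normalized smooth pullback followed by direct image along a fibration with fiber $C_w$. It is right t-exact by (T1).

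The second is, up to t-exact pullbacks, the intertwining functor $\Delta_{\tilde w}\star-$ between categories of twisted D-modules at Iwahori level. Here $\tilde w$ is the shortest element of the extended affine Weyl group that represents $C_w$. This functor is inverse to $\nabla_{\tilde w^{-1}}\star-$, by the usual reduction to simple reflections \cite{BB}. The inverse is right t-exact by the previous argument. So $\Delta_{\tilde w}\star-$ is right adjoint to a right t-exact functor, hence is left t-exact.
\done{Lemma \ref{lem-tilting}}

Put $\cF'=\cA\star\cF$ and $\cM'=(\coeff_x\cF'\otimes\cC)|_{\cY'}$. By the lemma, $\cF'$ lies in degrees $\leq0$, whatever $\lambda$ is.

\begin{lem}\label{lem-commute}
$\cA\star\cM_\Sigma\simeq\cM'_\Sigma$.
\end{lem}

\pf Convolution commutes with $p^!$, with restriction to $\cY_\Sigma$ and with tensoring by $\cC$, by base change and the projection formula. To see that it commutes with averaging, take an $S$-point of $\cY'$ and an adapted lattice $\cU$ so deep at $s$ that it acts trivially on $\Gr^{\leq\lambda}$. Then $\cU$ is also a lattice for each modification $\cP$ classified by $\cH_{\leq\lambda}$. By \eqref{eq-av}, both sides are the direct image of the same object on $\Bun_\cU\times_{\Bun'}\cH_{\leq\lambda}$.
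\done{Lemma \ref{lem-commute}}

\subsection{Proof of Proposition \ref{prop-nocoh}}\label{ssec-nocoh}

Fix $i$ and a divisor $E$ supported on $\Sigma$. Let
\[
\cI=\operatorname{im}\big(H^i(\cM_E)\to H^i(\cM_\Sigma)\big).
\]
It is supported on $\cY_E$, and it suffices to prove that $\cI=0$.

Since $\Sigma$ is infinite, $\cY_E$ is covered by the open substacks $\{v(\sigma)(s)\neq0\}$, where $s\in\Sigma$ lies outside $E$, $D$ and $\operatorname{div}\eta$. Fix such an $s$, and a smooth map from a connected affine scheme $S$ to this open substack. Then $\sigma$ is a section of $Y$ near $\{s\}\times S$. After localizing on $S$, we may choose a congruence lattice $\cU_0$ over $S$ that is small, adapted, and equal to $U_b$ near $s$. We will show that $\cI|_S=0$.

Let $\lambda=2m\check\rho$, where $m\geq1$ will be taken large. Below, a \emph{constant} is a number independent of $m$.

\medskip
\noindent\emph{Step 1: transporting $\cI$.} Put $\cH_E=\cH_{\leq\lambda}\times_{\Bun}\cY_E$. The map $\cH_E\to\cY'_\Sigma$ is proper. Let $\cQ$ be its image, a closed algebraic substack.

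By Lemmas \ref{lem-tilting} and \ref{lem-commute}, $\cA\star\cI$ is the image of
\[
H^i(\cA\star\cM_E)\to H^i(\cM'_\Sigma).
\]
The object $\cA\star\cM_E$ is supported on $\cQ$, so its map to $\cM'_\Sigma$ factors through the restriction $\cM'|_\cQ$. Hence
\begin{equation}\label{eq-subquot}
\cA\star\cI\text{ is a subquotient of }H^i(\cM'|_\cQ).
\end{equation}

\medskip
\noindent\emph{Step 2: an open part of $\cQ$.} Take a point of $\cH_E$. Trivialize $\cP$ and $\cP'$ on the formal disc at $s$, the latter compatibly with its level structure. The section is then $\sigma\in\overline Y(O)$ in the first frame and $\sigma'=g\sigma$ in the second, where $gG(O)\in\Gr^{\leq\lambda}$.

After changing the frame of $\cP$, we may write $g=nt^\mu$ with $n\in N(K)$. By \cite[\S3]{MV}, we have $\mu\leq\lambda$, and if $\mu=\lambda$ we may take $n\in N(O)$. By Lemma \ref{lem-phi}(2),
\[
\varphi(\sigma')=t^{-\langle\nu,\mu\rangle}\varphi(\sigma).
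\]
Since $\nu$ is regular, $\varphi(\sigma')$ has a pole of order at most $\langle\nu,\lambda\rangle$. Equality holds if and only if, in a suitable frame of $\cP$,
\begin{equation}\label{eq-open}
g=nt^\lambda,\qquad n\in N(O),\qquad\sigma\in Y_\varphi(O).
\end{equation}
This condition is preserved when the frame of $\cP'$ is changed by $G_1$. Indeed, $I^+=N(O)\cdot(B^-(O)\cap G_1)$, and conjugation by $t^{-\lambda}$ maps the second factor into $G_1$. So the equality defines an open substack $\cQ^\circ\subseteq\cQ$. Let $\cH^\circ\subseteq\cH_E$ be its preimage.

Under \eqref{eq-open}, we have $\psi(\sigma')=n\cdot t^\lambda\psi(\sigma)t^{-\lambda}$ with $\psi(\sigma)\in N(O)$. So $\sigma'$ determines $n$ modulo $t^\lambda N(O)t^{-\lambda}$, and hence determines $\cP$. Thus $\cH^\circ\to\cQ^\circ$ is proper, and each of its fibers is one point. It therefore induces a t-exact equivalence on D-modules.

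The stack $\cH^\circ$ is open in $\cH_\lambda\times_{\Bun}\cY_E$. So
\[
S_\lambda:=\cH^\circ\times_{\cY_E}S
\]
is smooth over $S$, of relative dimension $\langle2\rho,\lambda\rangle+\dim G$. It surjects onto $S$, because the $G$-translates of $Y_\varphi$ cover $Y$. The restriction of $\cA\star\cI$ to $\cQ^\circ$ is the normalized pullback of $\cI$ to $\cH^\circ$.

The map $S_\lambda\to\cH^\circ$ is smooth, of constant relative dimension. In view of \eqref{eq-subquot}, it now suffices to prove that
\begin{equation}\label{eq-goal}
\cM'|_{S_\lambda}\text{ lies in degrees }\leq\mathrm{const}-2m .
\end{equation}
Indeed, for large $m$ this forces the pullback of $\cI|_S$ to $S_\lambda$ to vanish.

\medskip
\noindent\emph{Step 3: the estimate.} We may replace $S$ by its reduced subscheme. Over $S_\lambda$, let $\cU_\lambda\subseteq\cU_0$ be the subgroup of automorphisms that also preserve $\cP'$ and its trivialization at $s$. It differs from $\cU_0$ only at $s$, where we now compute it.

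Locally on $S_\lambda$, choose frames as in \eqref{eq-open}. By Lemma \ref{lem-phi}(3), the image of $\sigma$ in $(G/P)(O)$ is $n_1w_0P$ for some $n_1\in N(O)$. We have $t^\lambda n_1t^{-\lambda}\in N(O)$. So after changing the frame of $\cP$ by $n_1$, we may assume that $n_1=1$ while keeping \eqref{eq-open}.

In this frame $\cU_0(O)=w_0U(O)w_0^{-1}$. The automorphisms of $\cP'$ with its level structure form the group $g^{-1}G_1g=t^{-\lambda}G_1t^\lambda$. Therefore
\[
\operatorname{Lie}\cU_\lambda(O)=\bigoplus_{\beta\in U}t^{1+2m\hgt\beta}\,\fg_{w_0\beta}\otimes O,
\]
where $\beta\in U$ means that $\beta$ is a root of $U$. It follows that $\cU_\lambda$ is a small adapted lattice for the point $S_\lambda\to\cY'$. By Riemann--Roch, the affine morphism $q:\Bun_{\cU_\lambda}\to S_\lambda$ has relative dimension
\[
o=\mathrm{const}+2m\sum_{\beta\in U}\hgt\beta .
\]
So $\Bun_{\cU_\lambda}$ is smooth over $S$, of relative dimension
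\[
d=o+\dim G+2m\sum_{\beta>0}\hgt\beta .
\]

By \eqref{eq-av} and the projection formula,
\[
\cM'|_{S_\lambda}\simeq q_*\big(\cN\otimes\exp(-\chi)\big)[-2o],
\]
where $\cN$ is the pullback of $\cC|_S\boxtimes\cF'$ along $\Bun_{\cU_\lambda}\to S\times\Bun'$. The object $\cC|_S$ lies in degrees $\leq0$ by (T3), and $\cF'$ lies in degrees $\leq0$ by Lemma \ref{lem-tilting}. By (T2), $\cN$ lies in degrees $\leq\dim\Bun'-d$. By (T1), $\cM'|_{S_\lambda}$ lies in degrees at most
\[
\dim\Bun'-d+2o=\mathrm{const}-2m\sum_{\beta>0,\ \beta\notin U}\hgt\beta .
\]
The last sum is at least $1$, because $U\neq N$. This proves \eqref{eq-goal}.
\done{Proposition \ref{prop-nocoh}}

This completes the proof of Theorem \ref{thm-critical}, and with it the proofs of Theorems \ref{thm-vanishing} and \ref{thm-main}.

\end{document}
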